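\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\C{\mathbb C}\def\K{\mathbb K}
\def\G{\Gamma}\def\vp{\varphi}\def\ep{\varepsilon}\def\de{\delta}
\def\TT{\mathcal T}\def\VV{\mathcal V}\def\WW{\mathcal W}
\def\RR{\mathcal R}\def\MM{\mathcal M}\def\CC{\mathcal C}
\def\fg{\mathfrak g}\def\fk{\mathfrak k}\def\fl{\mathfrak l}

\title{Entropy rigidity for negatively curved metrics of finite smoothness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We prove Katok's entropy conjecture for metrics of class $C^r$, where $r$ is finite and depends only on the dimension and the pinching. More generally, such a metric is locally symmetric as soon as its Liouville measure is the equilibrium state of a $C^r$ potential. The proof starts from a structure theorem for arbitrary transitive Anosov flows whose SRB measure has a $C^r$ potential.
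\end{abstract}
\maketitle

\section{Introduction}

The geodesic flow of a closed manifold $M$ of negative curvature preserves many probability measures, and one would like to read the geometry of $M$ from the way they compare. Two of them stand out. The Liouville measure is the normalised volume of the unit tangent bundle $SM$. The Bowen--Margulis measure is the unique measure of maximal entropy. On the boundary of the universal cover, they correspond to the visual and Patterson--Sullivan measure classes.

The two measures coincide when $M$ is locally symmetric. A.\,Katok proved the converse for surfaces and conjectured it in general \cite{Ka}. Local results are due to L.\,Flaminio \cite{Fl} and T.\,Humbert \cite{Hu}. A recent preprint of OpenAI proves the conjecture for $C^\infty$ metrics in every dimension at least three \cite{OA}.

\medskip

This paper asks whether the rigidity survives when only finitely many derivatives are available. Differentiability is essential to the phenomenon. The Liouville measure is always the equilibrium state of a H\"older potential, and W.\,Parry's synchronisation turns it into the measure of maximal entropy of a H\"older time change \cite{Pa}. For volume-preserving Anosov flows on $3$-manifolds, five derivatives are enough, by a theorem of J.\,De Simoi, M.\,Leguil, K.\,Vinhage and Y.\,Yang \cite{DLVY} which extends work of P.\,Foulon \cite{Fo}. We show that, for geodesic flows, finitely many derivatives are enough in every dimension.

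Our argument does not use \cite{OA}. We write the hypothesis as a linear relation between a section which is regular along unstable leaves and a section which is regular along stable leaves. We prove that such a relation comes from a regular geometric structure on an open dense set. Negative curvature then forces the local symmetries of this structure to form a finite-dimensional semisimple Lie algebra. We conclude with the theorems of Y.\,Benoist, P.\,Foulon and F.\,Labourie \cite{BFL} and of G.\,Besson, G.\,Courtois and S.\,Gallot \cite{BCG}.

Several ingredients have a history. Expansions at a periodic orbit detect the regularity of the foliations in \cite{HK,DLVY}. Algebraic hulls and open dense homogeneous sets come from R.\,Zimmer and M.\,Gromov \cite{Fe,Gr}, and are central to \cite{BFL}. Interpolation on grids of leaves is J.-L.\,Journ\'e's idea \cite{Jo}.

\subsection{Rigidity of the Liouville measure}

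Recall that the equilibrium state of a H\"older function $\psi$ is the invariant probability measure $m$ which maximises $h(m)+\int\psi\,dm$.

\begin{theorem}\label{main}
For every $d\ge3$ and $b\ge1$, there is an integer $r=r(d,b)$ with the following property. Let $M$ be a closed connected $d$-manifold with a $C^r$ Riemannian metric whose sectional curvature lies in $[-b^2,-1]$. If the Liouville measure is the equilibrium state of a $C^r$ function on $SM$, then $M$ is locally symmetric.
\end{theorem}

Equivalently, the mean curvature of the horospheres is not cohomologous to a $C^r$ function unless $M$ is locally symmetric. The zero potential gives Katok's conjecture in finite smoothness.

\begin{corollary}\label{katok}
For $M$ and $r$ as in Theorem \ref{main}, the following are equivalent.
\begin{itemize}
\item[(i)] The Liouville entropy equals the topological entropy.
\item[(ii)] The visual and Patterson--Sullivan measures are not mutually singular.
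\item[(iii)] $M$ is locally symmetric.
\end{itemize}
\end{corollary}

For $C^\infty$ metrics this is the theorem of \cite{OA}, and we claim no credit for that case. One gain from finite smoothness is that uniform statements require bounds on finitely many derivatives only.

\begin{corollary}\label{gap}
Consider a $C^r$-compact set of metrics on $M$ with curvature in $[-b^2,-1]$, none of which is locally symmetric. On this set, the difference between the topological and Liouville entropies is bounded away from zero.
\end{corollary}

Our value of $r$ is not explicit, and it depends on the pinching. We do not settle the conjecture for $C^2$ metrics.

\subsection{General Anosov flows}

Let $\vp_t$ be a transitive Anosov flow with generator $X$ on a closed manifold $Y$. We rescale time so that, for some $b\ge1$ and all $t\ge0$,
\begin{equation}\label{rates}
\|D\vp_t|_{E^s}\|+\|D\vp_{-t}|_{E^u}\|\le Ce^{-t},\qquad \|D\vp_{\pm t}\|\le Ce^{bt}.
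\end{equation}
We regard $E^u$ and $E^s$ as subbundles of $\TT=TY/\R X$. The first half of the proof needs neither a contact form nor an invariant volume.

\begin{theorem}\label{flag}
For every $k$, there is an integer $r$, depending only on $k$, $\dim Y$ and $b$, with the following property. Assume that the flow is $C^r$ and that its SRB measure is the equilibrium state of a $C^r$ function. Then, over an open dense invariant set, there is an invariant flag $0=V_0\subset\dots\subset V_l=\TT$ of class $C^k$ such that, for each $i$,
$$V_i\subset V_{i-1}+E^u\qquad\hbox{or}\qquad V_i\subset V_{i-1}+E^s.$$
\end{theorem}

By suspension, the theorem also applies to Anosov diffeomorphisms. Conversely, if such a flag exists on all of $Y$, then the Jacobians of the expanded quotients give a $C^{k-1}$ potential for the SRB measure.

\subsection{Outline of the paper}

Section \ref{S2} turns the hypothesis into a linear relation, and Section \ref{S3} derives a regular subbundle from it. Theorem \ref{flag} is proved in Section \ref{S4}. In Section \ref{S5}, we exclude invariant foliations with flat leaves in the space of geodesics. Theorem \ref{main} and its corollaries are proved in Section \ref{S6}. The appendices contain two regularity results.

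\subsection{Notation}

The \emph{data} are the dimension and $b$. An object is \emph{regular} if it is of class $C^k$, where $k$ can be made as large as we wish by taking $r$ large \emph{in terms of $k$ and the data only}. Each step below loses a number of derivatives controlled in this way, and the number of steps is bounded. Multiplicative constants, including those in $O(\cdot)$, may depend on the flow.

\section{Anosov flows and their Jacobians}\label{S2}

Until the end of Section \ref{S4}, we work under the assumptions of Theorem \ref{flag}. We use the following standard facts \cite{FH}.
\begin{itemize}
\item The stable and unstable leaves are regular with uniform bounds. Their tangent spaces are $\theta$-H\"older, where $\theta\in(0,1]$ depends only on $b$.
\item The derivatives of order $j\ge1$ of $\vp_t$ are $O(e^{jb|t|})$. Along unstable leaves, those of $\vp_{-t}$ are $O(e^{-t})$ for $t\ge0$, and symmetrically along stable leaves.
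\item Periodic orbits are dense, and both weak foliations are minimal.
\end{itemize}
On a disc transverse to the flow, the weak foliations cut out two transverse foliations, which we also call stable and unstable.

A \emph{large set} is a nonempty open invariant subset of $Y$. It is dense, and it contains the weak stable and unstable leaves of each of its periodic orbits. We shrink large sets without comment. A \emph{flow bundle} is a regular vector bundle with a regular linear lift of the flow, whose rank and exponential growth rate are bounded in terms of the data.

\begin{lemma}\label{split}
A continuous invariant subbundle $W\subset\TT$ over a large set is the sum of $W\cap E^u$ and $W\cap E^s$, and both summands have constant dimension.
\end{lemma}

\begin{proof}
The two dimensions are upper semicontinuous. Their sum is at most $\dim W$, with equality at periodic points, hence everywhere. So both are locally constant and invariant, and transitivity makes them constant.
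\end{proof}

Let $n=\dim E^u$. H\"older potentials with the same equilibrium state are cohomologous up to a constant \cite{FH}. The infinitesimal unstable Jacobian is therefore cohomologous to a regular function $\psi$. We lift the flow to $\WW=\mathrm{Sym}^2(\bigwedge^n\TT)$ by its derivative multiplied by $\exp(-2\int_0^t\psi\circ\vp_s\,ds)$. Then the line $\mathrm{Sym}^2(\bigwedge^nE^u)$ has a continuous invariant section $\Omega$ without zeros.

Let $\vartheta$ be the linear form on $\WW$ obtained by projecting to $E^u$ along $E^s$ and dividing by $\Omega$. In the flow bundle $\VV=\WW\oplus\R$ and its dual, set
$$u=(\Omega,1),\qquad u^*=(\vartheta,-1).$$
These sections are invariant, and $u^*\cdot u=0$.

\begin{lemma}
The section $u$ is regular along unstable leaves, and $u^*$ is regular along stable leaves.
\end{lemma}

\begin{proof}
The line $\R\Omega$ is regular along unstable leaves, and so is its infinitesimal expansion rate $J$. For $z,z'$ on one unstable leaf,
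$$\log|\Omega(z)|-\log|\Omega(z')|=\int_0^\infty\big(J(\vp_{-t}z)-J(\vp_{-t}z')\big)\,dt,$$
and we may differentiate under the integral. The line $\R\vartheta$ depends only on $E^s$, so the same argument applies to it with time reversed.
\end{proof}

\section{Linear relations}\label{S3}

\begin{proposition}\label{relation}
Over a large set, there is a regular invariant subbundle $F\subset\VV$ such that $u\in F\subset\ker u^*$.
\end{proposition}

We first construct $F$ along the leaves of one periodic point.

\begin{lemma}\label{periodic}
There are open discs $\Delta^u$ and $\Delta^s$ in the unstable and stable leaves of a periodic point, and regular subbundles $F^u$ and $F^s$ of $\VV$ above them, such that $F^u\subset\ker u^*$, $u\in F^s$, and the flow maps $F^u$ onto $F^s$ along every orbit which meets both discs.
\end{lemma}

\begin{proof}
Call \emph{relation} a regular section $a$ of $\VV^*$, defined on an open part of a stable leaf, such that $a\cdot u=0$.

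\medskip\noindent\emph{Normal form.}
Let $f$ be the return map at a periodic point of period $T$. Write the hyperbolic part of its derivative as $\Lambda^T$, where, in suitable coordinates $(x,y)$, the group $\Lambda^t$ multiplies $x_i$ by $e^{t\chi_i}$ and $y_i$ by $e^{-t\chi'_i}$. Here $\chi_i,\chi'_i\in[1,b]$.

We use the finitely smooth form of Sternberg's theorem \cite{BLW}. At a hyperbolic fixed point, terms of high order can be removed by a $C^k$ change of coordinates, and a function vanishing to high order is a $C^k$ coboundary. The order and the smoothness required depend only on $k$ and the data. Together with the Poincar\'e--Dulac reduction, this gives regular coordinates in which $f$ is a polynomial map commuting with $\Lambda^t$. After rescaling $\WW$ by a regular function, the integral of $\psi$ up to the first return is a $\Lambda$-invariant polynomial.

The return map of $\VV$ then commutes with a diagonal extension of $\Lambda^t$, which multiplies the basis vector $e_l$ by $e^{-t\nu_l}$, with $|\nu_l|\le\nu=4nb$. We write this return map as $\Lambda^Tf_0$. The linear parts of $f_0$, on the base and on the central fibre, have eigenvalues of modulus one.

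Give $x_i$, $y_i$ and $e_l^*$ the weights $\chi_i$, $\chi_i'$ and $\nu_l$, and let $|\beta|$ be the weight of $y^\beta$. For a small $z$ on the $y$-axis, the unstable leaf $L$ through $z$ is a graph $y=A(x)$, along which $u=\sum u_l(x)e_l$. For $w\in\R$, define a finitely supported family $D_{z,w}$ of polynomials in $x$ as follows. Its entry of index $(\beta,l)$ is the part of weight $w-|\beta|-\nu_l$ in the Taylor expansion of $A^\beta u_l$ at $0$. We view $D_{z,w}$ as a family of vectors indexed by $\beta$.

\medskip\noindent\emph{A count.}
Let $m$ be the rank of $\VV$, and let $N(w)$ be the number of $\beta$ with $|\beta|\le w$. Choose $w_0$, depending only on the data, such that
$$N(w_0+\nu)<(1+1/m)\,N(w_0-\nu).$$
Let $\MM$ be the span over $\R(x)$ of all $D_{z,w}$ with $w\le w_0$. Let $q$ be the dimension of the subspace $\MM_0$ of families supported at $\beta=0$.

The space $\MM$ is stable under the shifts $(S_iD)_\beta=D_{\beta+1_i}$. Indeed, $S_iD_{z,w}=\sum_cA_i^{(c)}D_{z,w-\chi_i'-c}$, where $A_i^{(c)}$ is the part of weight $c$ of $A_i$. Order the multi-indices totally, compatibly with their degree. If $\beta$ is the largest index in the support of $D\in\MM$, then $S^\beta D$ lies in $\MM_0$, and its only entry is $D_\beta$. Hence
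$$\dim\MM\le q\,N(w_0+\nu).$$

Let $q'$ be the rank over $\R(y)$ of the homogeneous polynomial relations of weight at most $w_0$ on the $y$-axis near $0$. Choose $m-q'$ of the forms $e_l^*$ which are independent modulo these relations. A polynomial section $\sum a_{\beta l}y^\beta e^*_l$ pairs with $D_{z,w}(0)$, and the result is its component of weight $w$ applied to $u$ at $z$. Therefore no nonzero combination of the chosen $y^\beta e_l^*$ with $|\beta|\le w_0-\nu$ is annihilated by all the $D_{z,w}(0)$ with $w\le w_0$. Setting $x=0$ can only lower the rank, so
$$\dim\MM\ge(m-q')\,N(w_0-\nu).$$
By the choice of $w_0$, we get $q\ge m-q'$.

Clearing denominators, we obtain $q$ generically independent polynomial sections $v(x)$ of $\VV$ on the $x$-axis. Each of them, placed at $\beta=0$, is a sum of terms $c(x)D_{z,w}$ with $c$ polynomial and $w\le w_0$.

\medskip\noindent\emph{Every relation annihilates these sections.}
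Let $x_0$ be a small point of the $x$-axis, let $x=B(y)$ be its stable leaf, and let $a(y)$ be a relation near $x_0$. For a family $D$, put
$$I(D)=\sum_\beta\frac1{\beta!}\,\partial_y^\beta\big[a(y)\cdot D_\beta(B(y))\big]_{y=0}.$$
Since $I(v)=a(0)\cdot v(x_0)$, it is enough to prove that $I(cD_{z,w})=0$ for $w\le w_0$.

Let $(A_j,u_j)$ describe the leaf $f^jL$ over a fixed ball containing $x_0$. This leaf meets $x=B(y)$ at the fixed point $y_j$ of $A_j\circ B$, where the function $\Phi_j=a\cdot(cu_j)\circ B$ vanishes. Lagrange's inversion formula gives
\begin{equation}\label{lagrange}
\begin{split}
0&=\frac{\Phi_j(y_j)}{\det(1-D(A_j\circ B)(y_j))}\\
&=\sum_{\deg\beta<k}\frac1{\beta!}\,\partial^\beta\big[\Phi_j\,(A_j\circ B)^\beta\big](0)+O\big(\|A_j\|_{C^{k+1}}^k\|u_j\|_{C^k}\big).
\end{split}
\end{equation}
This is Taylor's formula in $t$ for the same quotient with $A_j$ replaced by $tA_j$.

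To estimate the terms, write $f^jL=\Lambda^{jT/2}f_0^j\Lambda^{jT/2}L$. The graph $\Lambda^{jT/2}L$ is $O(e^{-jT/2})$-close to the $x$-axis, together with its derivatives. The map $f_0^j$ preserves this axis. On the ball of radius $e^{-jT/4}$, the derivatives of $f_0^{\pm j}$ are at most $e^{o(j)}$. So the image of the graph under $f_0^j$ contains a graph over $|x|\le e^{-jT/3}$ with derivatives at most $e^{o(j)}$. Applying $\Lambda^{jT/2}$ again, we find on the fixed ball
$$|D^iA_j|\le e^{jT(o(1)-(i+1)/2)},\qquad |D^iu_j|\le e^{jT(\nu+o(1)-i/2)}.$$
Take $k$ large in terms of the data. Then the remainder in \eqref{lagrange} is $O(e^{-jT(w_0+1)})$. With the same error, we may replace each $A_j^\beta u_j$ by its Taylor polynomial at $0$, of an order which again depends only on the data.

Let $D^j_w$ be the family attached to the jet of $f_0^jL$ as $D_{z,w}$ was to $L$. Its coefficients belong to the finite-dimensional space of polynomials of weight $w$ in the Taylor coefficients of $(A,u)$ which are linear in $u$. The map $f_0$ acts on this space, since it commutes with $\Lambda^t$, which contracts every Taylor coefficient of $A$. The action is triangular with respect to the degree and the order of the jets, and its diagonal blocks come from the linear parts of $f_0$. Its eigenvalues therefore have modulus one. Thus $t_w(j)=I(cD^j_w)$ is a finite sum of terms $Cj^i\zeta^j$ with $|\zeta|=1$.

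Since $f^jL=\Lambda^{jT}f_0^jL$, equation \eqref{lagrange} now reads
$$\sum_{w<w_0+1}e^{-jTw}\,t_w(j)=O\big(e^{-jT(w_0+1-o(1))}\big).$$
By induction on $w\le w_0$, each $t_w(j)$ decays exponentially, and hence vanishes identically. At $j=0$, this is the claim.

\medskip\noindent\emph{Conclusion.}
Choose $\Delta^u$ where the sections $v$ are independent, and let $F^u$ be their span. Choose $\Delta^s$ where $q'$ polynomial relations are independent, and let $F^s$ be their common kernel. Then $u\in F^s$, and $F^u\subset\ker u^*$ because $u^*$ is a relation. The flow preserves relations, so it maps $F^u$ into $F^s$. Equality follows from $q\ge m-q'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{relation}]
Apply Proposition \ref{journe} to the lines $\bigwedge^qF^u$ and $\bigwedge^qF^s$. By continuity, the resulting line is decomposable, so it defines a regular invariant subbundle $F$. The inclusions $u\in F\subset\ker u^*$ hold on a dense set, hence everywhere.
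\end{proof}

\section{The algebraic hull}\label{S4}

Let $V=\R^{\dim Y-1}$. For $J\ge1$, let $\mathrm{Fr}_J$ be the principal bundle of $J$-jets of charts of the local orbit space of the flow. Consider its invariant $C^k$ reductions, over large sets, to real algebraic subgroups. The least dimension of such a subgroup is a bounded nondecreasing function of $k$, so it is constant on long intervals.

For $r$ large in terms of $J$ and the data, we may therefore choose a regular reduction $P$ whose dimension is still minimal among the reductions having a prescribed number of derivatives fewer. We call $P$ a \emph{hull}. It has the following property.

\begin{itemize}
\item[$(*)$] Let an equivariant, flow-invariant map from $P$ to a real algebraic variety be given, within the prescribed loss of derivatives. Then it is constant, after the structure group is replaced by a subgroup of finite index.
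\end{itemize}

Indeed, by topological transitivity and Rosenlicht's stratification, the map takes its values in one orbit over a large set \cite[Chap.\,6]{Fe}. The preimage of a point is a reduction to its stabiliser, so the orbit is finite.

Let $G\subset GL(V)$ be the Zariski closure of the linear part of the structure group. Subspaces invariant under $G$ define regular invariant subbundles of $\TT$. Fix a frame of $P$ above a periodic point $p$. The return map is then an element of $G$, and the logarithm $H$ of its hyperbolic part lies in the Lie algebra of $G$.

\begin{lemma}\label{pure}
Some Levi subgroup of $G$ preserves $E^u(p)$ and $E^s(p)$. In particular, on each composition factor of the $G$-module $V$, the eigenvalues of $H$ all have the same sign.
\end{lemma}

\begin{proof}
Let $F_1$ be the projection of $F$ to $\WW$, and let $F_0=F\cap\WW$. Since $u\in F\subset\ker u^*$, these are regular invariant subbundles, and $F_1=F_0\oplus\R\Omega$. By $(*)$, their fibres at $p$ are $G$-invariant.

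Choose a Levi subgroup $G'$ whose Lie algebra contains $H$ \cite{Mo}. It preserves a line complementary to $F_0$ in $F_1$. The eigenvalue of $H$ on this line is the same as on $\R\Omega$. This is the largest eigenvalue of $H$ on $\WW$, and it is simple. So the line is $\R\Omega$, and $G'$ preserves $E^u(p)$. A $G'$-invariant complement of $E^u(p)$ is $H$-invariant, hence equal to $E^s(p)$. Finally, the composition factors of $V$ are its irreducible $G'$-summands.
\end{proof}

\begin{proof}[Proof of Theorem \ref{flag}]
Take the flag defined by a composition series of $V$. The required inclusions hold at $p$ by Lemma \ref{pure}, and everywhere by Lemma \ref{split}.
\end{proof}

\section{Flat leaves in the space of geodesics}\label{S5}

From now on, $M$ satisfies the assumptions of Theorem \ref{main}, $Y=SM$ and $\G=\pi_1(M)$. The bounds \eqref{rates} hold, and the SRB measure is the Liouville measure.

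Let $N=S\widetilde M/\R$ be the space of oriented geodesics. A point $z\in N$ is determined by its endpoints $(z^-,z^+)$. The unstable leaves are the level sets of $z^-$, and the stable leaves are those of $z^+$. The contact form $\lambda$ is a connection on $S\widetilde M\to N$, whose curvature is a symplectic form $\omega$. The flip $(z^-,z^+)\mapsto(z^+,z^-)$ is regular, commutes with $\G$, exchanges $E^u$ and $E^s$, and reverses $\omega$.

Flow-invariant transverse objects on $SM$ are the same as $\G$-invariant objects on $N$. We call them \emph{canonical} if they are also invariant under the flip. Large sets will be taken flip-invariant.

\begin{proposition}\label{flat}
No large set $O\subset N$ carries a canonical regular foliation of positive dimension together with a canonical regular leafwise connection which is flat, torsion-free, and makes the restriction of $\omega$ parallel.
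\end{proposition}

Assume that such a foliation exists, and let $D$ be its tangent bundle. We will show that its leaves have a global product structure, as in J.\,Plante's study of jointly integrable foliations \cite{Pl}. The difficulty is that the foliation may be singular outside $O$.

\subsection{Parallel subbundles}

\begin{lemma}
There are nonzero regular invariant subbundles $K^u\subset D\cap E^u$ and $K^s\subset D\cap E^s$ which are parallel along the leaves.
\end{lemma}

\begin{proof}
Take a hull $P$ with $J=1$, and let $U\subset V$ be the subspace corresponding to $D$. Above a leaf, the canonical form and the connection form combine into a $1$-form on $P$ with values in $\mathfrak{aff}(U)$. It satisfies the Maurer--Cartan equation. By $(*)$, its image is a fixed subspace $\fk$, which is therefore a subalgebra. The group $G$ normalises $\fk$. The elements of $\fk$ vanishing at $0$ form the image $\fk_0$ of the Lie algebra of $G$. In particular, $\fk_0$ contains $H|_U$, which is diagonalisable and invertible.

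Let $\mathfrak r$ be the radical of $\fk$, and let $\mathfrak n=[\fk,\mathfrak r]$. Choose a Levi subalgebra stable under $\mathrm{ad}\,H$ \cite{Mo}. Its fixed points form a nonempty affine subspace invariant under $e^{tH}$, and such a subspace contains $0$. So this subalgebra lies in $\fk_0$. The kernel of $\mathrm{ad}\,H$ also lies in $\fk_0$, and its other eigenspaces in $\mathfrak r$ lie in $\mathfrak n$. Hence $\fk=\fk_0+\mathfrak n$.

The linear parts of the elements of $\mathfrak n$ are nilpotent, so their common kernel is a nonzero $G$-module. An irreducible submodule is stable under the linear parts of all of $\fk$, and thus defines a parallel subbundle. By Lemmas \ref{pure} and \ref{split}, it lies in $E^u$ or in $E^s$. The flip gives the other subbundle.
\end{proof}

\subsection{Long rectangles}

Let $p\in O$ be periodic. In a foliation box around $p$, choose small leafwise parallel fields $Z^u\in K^u$ and $Z^s\in K^s$ without zeros. They commute. For $z$ near $p$, lift $z$ to $S\widetilde M$ by a fixed local section. Follow the horizontal lift of $Z^s$ for time $s\in[0,1]$, then that of $Z^u$ for time $t\in[0,1]$, and call the endpoint $c_s(t)$.

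Each $c_s$ lies in a strong unstable leaf and lifts a leafwise geodesic. The field $Z_s(t)=\partial_sc_s(t)$ is the horizontal lift of $Z^s$ plus $\kappa tX$, where $\kappa=\pm\omega(Z^u,Z^s)$ is constant on the leaf. We use these two descriptions to continue $c_s$ and $Z_s$ beyond $t=1$, as long as the leafwise geodesic exists. Thus $Z_s(t)-\kappa tX$ is always a strong stable vector.

\begin{lemma}\label{rect}
For almost every $z$ near $p$, the curves $c_0$ and $c_1$ are defined on $[0,\infty)$, and $c_0(t)^+=c_1(t)^+$ for all $t$.
\end{lemma}

The proof propagates polynomial approximations along the flow, in the spirit of Y.\,Yomdin \cite{Yo}.

\begin{proof}
Fix $R>1$. Let $\de=e^{-T}$ tend to $0$ along the powers of $1/2$, and set $\ep=1/(12b^2)$.

\medskip\noindent\emph{Good parameters.}
Fix a compact set with nonempty interior in the part of $SM$ corresponding to $O$. Call $s$ \emph{good} if $\vp_{-\tau}c_s(0)$ projects into this set for some $\tau\in[T,QT]$. The volume of the orbits which avoid an open set for a given time decays exponentially with that time \cite{Ki}. So we may fix $Q$ such that, for each $s$, the set of $z$ for which $s$ is bad has volume $O(\de^3)$.

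By Fubini's theorem and the Borel--Cantelli lemma, for almost every $z$ and all small $\de$, there is a chain $0=s_0<s_1<\dots$ of $O(1/\de)$ good parameters which ends at $1$ and has gaps at most $\de$. We fix such a $z$.

For good $s$, the initial speed of $\vp_{-\tau}c_s$ is $O(e^{-\tau})$. So $c_s$ is defined on $[0,R]$. Moreover, the derivatives of order $j$ of $\vp_{-\tau}c_s$ and $D\vp_{-\tau}Z_s$ are $O(e^{-j\tau})$ and $O(e^{(b-j)\tau})$ respectively.

\medskip\noindent\emph{Polynomial approximation.}
We use charts from a fixed finite atlas of $SM$. Polynomials $\Pi$ of bounded degree satisfy
\begin{equation}\label{poly}
\sup_{[0,R]}|\Pi|\le C\sup_{[0,1]}|\Pi|.
\end{equation}
Let $s$ be good and $1\le t_1\le R$, and assume that $c_s([0,t_1])$ lies in a fixed compact subset of $S\widetilde M$. Put $L=2/\ep$. We claim that, for $\sigma\in[\ep T,\tau]$, the curve $\vp_{-\sigma}c_s$ and the field $D\vp_{-\sigma}Z_s$ are approximated on $[0,t_1]$ by polynomials of degree bounded independently of $\de$, with errors
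$$O(e^{-(L+2b)\sigma})\quad\hbox{and}\quad O(e^{-L\sigma})\quad\hbox{respectively}.$$

For $\sigma=\tau$, this is Taylor's formula. Assume it for $\sigma$, and let $(1-\frac1{2b})\sigma\le\sigma'\le\sigma$. The curve $\vp_{-\sigma}c_s$ has diameter $O(e^{-\sigma})$. The field $D\vp_{-\sigma}Z_s$ is $O(e^{b\sigma})$ on $[0,1]$, hence on $[0,t_1]$ by \eqref{poly}. The derivatives of order $j$ of $\vp_{\sigma-\sigma'}$ are $O(e^{j\sigma/2})$. So the Taylor expansion of this map at order $j$ has remainder $O(e^{-j\sigma/2})$ along the curve, and similarly for its derivative.

Substitute the approximating polynomials into these expansions. The old errors are multiplied by $O(e^{b(\sigma-\sigma')})$, which is allowed since $L\ge b$. The error in the curve contributes $O(e^{(1+b)\sigma}e^{-(L+2b)\sigma})$ to the error in the field. This proves the claim for $\sigma'$, and boundedly many steps reach $\ep T$. Observe that the degree depends on $Q$, but the order $j$ depends only on $b$.

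\medskip\noindent\emph{Comparison of neighbouring curves.}
Let $s<s'$ be consecutive in the chain, and assume that both curves stay in the fixed compact set on $[0,t_1]$. In a chart, consider
$$\vp_{-\ep T}c_{s'}-\vp_{-\ep T}c_s-(s'-s)\,D\vp_{-\ep T}Z_s.$$
On $[0,1]$, where $c_s(t)$ is regular in both variables, this is $O(\de^{2-2b\ep})$. By the claim and \eqref{poly}, the same bound holds on $[0,t_1]$, and $D\vp_{-\ep T}Z_s=O(\de^{-b\ep})$ there. In particular,
\begin{equation}\label{near}
d(c_s(t),c_{s'}(t))=o(1)\qquad(0\le t\le t_1).
\end{equation}
Now flow forward to the time $T'=b\ep T$. The strong stable part of the field becomes $O(\de^\ep)$. The remainder and the quadratic terms are $O(\de^{2-4b\ep-2b^2\ep})=O(\de^{3/2})$. Hence
\begin{equation}\label{step}
d\big(\vp_{T'}c_{s'}(t),\ \vp_{T'+\kappa t(s'-s)}c_s(t)\big)=O(\de^{1+\ep}).
\end{equation}

\medskip\noindent\emph{Induction along the chain.}
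Suppose that \eqref{step} holds on $[0,R]$ for all the steps up to $s_i$. The maps $\vp_{\kappa ts}$ are uniformly bi-Lipschitz, so summing gives
\begin{equation}\label{sum}
d\big(\vp_{T'}c_{s_i}(t),\ \vp_{T'+\kappa ts_i}c_0(t)\big)=O(\de^\ep)\le1.
\end{equation}
The footpoint $y$ of $\vp_{T'}c_{s_i}(t)$ is thus at distance at most $T'+O(1)$ from a base point $o$. The Busemann function of $\eta=c_{s_i}(0)^-$, normalised at $o$, equals $T'+O(1)$ at $y$. So the Gromov product $(\eta|y)_o$ is bounded, and the geodesic of $c_{s_i}(t)$ passes at bounded distance from $o$. As the Busemann function is bounded at $c_{s_i}(t)$, this vector lies in a compact set. That set depends only on $z$ and $R$, because we used only the bound $1$ in \eqref{sum}.

Take the closed $1$-neighbourhood of that set as the fixed compact set. Let $t_1$ be the first time at which $c_{s_{i+1}}$ is at distance $1$ from $c_{s_i}$, or $R$ if there is none. By \eqref{near}, $t_1=R$, and the induction continues. At the end, \eqref{sum} holds for $s_i=1$ with $T'\to\infty$. So $c_0(t)$ and $c_1(t)$ have the same forward endpoint.
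\end{proof}

\begin{proof}[Proof of Proposition \ref{flat}]
First take $z=p$. The leafwise exponential map from $K^u(p)$ to the unstable leaf of $p$ is an embedding near $0$. It commutes with the return map, which expands both spaces, so it is globally defined and proper. Hence $\xi(t)=c_0(t)^+$ is defined for all $t\ge0$, differs from $p^-$, and tends to $p^-$.

Let $\eta=c_1(0)^-$, so that $\eta\ne p^-$. The geodesic $(\eta,p^-)$ lies in the stable leaf of the flip of $p$, hence in $O$. So there is $t_0$ such that $(\eta,\xi(t))$ stays well inside one foliation box for $t\ge t_0$.

Now let $z$ tend to $p$ through points given by Lemma \ref{rect}. For every $R$, the leafwise geodesics defined by $c_1$ converge uniformly on $[t_0,R]$ to $t\mapsto(\eta,\xi(t))$. They stay in the box during this interval, so their speed is $O(1/(R-t_0))$. Letting $R\to\infty$, we find that $\xi$ is constant on $[t_0,\infty)$. This is a contradiction.
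\end{proof}

\section{Local symmetries and rigidity}\label{S6}

\subsection{The equations of the hull}

Let $P\subset\mathrm{Fr}_J$ be a hull over $O\subset N$, with $J$ to be fixed below. By $(*)$, the group $G$ preserves a symplectic form on $V$ corresponding to $\omega$. Let $P_j$ be the projection of $P$ to $\mathrm{Fr}_j$. Let $\RR_j$ be the bundle of $j$-jets of vector fields whose lift to $\mathrm{Fr}_j$ is tangent to $P_j$ above the point considered. In particular, $\RR_0=TN$. These bundles have three properties.
\begin{itemize}
\item[(a)] The projection $\RR_{j+1}\to\RR_j$ is onto.
\item[(b)] In the frames given by $P$, the kernel of $\RR_j\to\RR_{j-1}$ is a fixed subspace $\fg_j\subset\mathrm{Sym}^jV^*\otimes V$, and $\fg_1$ is the Lie algebra of $G$.
\item[(c)] If a differential operator of order at most $j$ annihilates $\RR_j$, then its first derivatives annihilate $\RR_{j+1}$.
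\end{itemize}
Only (c) needs a proof. A point of $P_{j+1}$ gives a frame of the tangent space of $\mathrm{Fr}_j$ at its projection. By $(*)$, the position of $TP_j$ in this frame is constant. So a $(j+1)$-jet of diffeomorphism which respects $P_{j+1}$ respects $P_j$ to first order. Differentiating gives (c).

The bundles $\RR_j$ are canonical. Indeed, the flip carries $P$ to a reduction $P'$ of the same dimension and regularity. Apply $(*)$ to the map which records the position of $P'$ relative to $P$. It shows that $P'$ is locally a right translate of $P$, and right translation does not change $\RR_j$.

Let $\Xi_j$ be the set of $\xi\in V_\C^*$ such that $\xi^j\otimes w\in\fg_j\otimes\C$ for some $w\neq0$. The real vectors annihilated by $\Xi_j$ define a canonical regular distribution $\CC_j$. The next lemma is a finite-order version of the integrability of characteristics \cite{GQS,Ga}.

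\begin{lemma}\label{char}
There is $J$, depending only on $\dim V$, with the following property. Let $\RR_0,\dots,\RR_J$ be bundles of class $C^J$ satisfying {\rm(a)--(c)}, with a frame of class $C^J$ in {\rm(b)}. Then, for each point, there is $1\le j\le J-2$ such that either $\fg_j=0$, or $\Xi_j\ne\{0\}$ and $\CC_j$ is involutive at that point.
\end{lemma}

\begin{proof}
We use O.\,Gabber's theorem \cite{Ga}. Let $\mathcal A$ be a filtered ring whose graded ring is a commutative Noetherian $\mathbb Q$-algebra, and let $\MM$ be a filtered module with $\mathrm{gr}\,\MM$ finitely generated. Then the radical of the annihilator of $\mathrm{gr}\,\MM$ is closed under the Poisson bracket.

Suppose that there is a counterexample for every $J$. Take the ultraproduct of the Taylor coefficients of the bundles and the frames at the offending points. We obtain an infinite sequence $(\RR_j)$ satisfying (a)--(c) over $\K[[z]]$, where $\K$ is an ultrapower of $\R$.

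Let $\mathcal A$ be the ring of differential operators over $\K[[z]]$. By (c), the operators which annihilate the $\RR_j$ form a submodule of $\mathcal A^{\dim V}$. Let $\MM$ be the quotient. By (a) and (b),
$$\mathrm{gr}\,\MM=\K[[z]]\otimes\bigoplus\nolimits_j\fg_j^*,$$
where $\fg_0=V$ and $\mathrm{Sym}\,V$ acts by the transposes of contractions.

Over the algebraic closure of $\K$, the algebraic cones $\Xi_j$ decrease. For large $j$, they equal the support of the finitely generated module $\bigoplus\fg_j^*$. If this support is $\{0\}$, then $\fg_j=0$ for large $j$. Otherwise, for large $j$, the elements of degree one in the radical of the annihilator of $\mathrm{gr}\,\MM$ are the formal sections of $\CC_j$. They are closed under brackets by Gabber's theorem.

In both cases, the conclusion holds for a fixed $j$. It is a first-order statement about finitely many Taylor coefficients. By \L o\'s's theorem, it holds for infinitely many of the counterexamples, which is absurd.
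\end{proof}

We now fix this value of $J$.

\begin{lemma}
We have $\fg_j=0$ for some $j\le J-2$.
\end{lemma}

\begin{proof}
Otherwise, by Lemma \ref{char}, there is $j$ such that $\Xi_j\ne\{0\}$ and $\CC_j$ is involutive on a set with nonempty interior. By invariance, $\CC_j$ is involutive on a large set.

Let $0\ne\xi\in\Xi_j$. Contracting, we find $\xi\otimes w\in\fg_1\otimes\C$ with $w\ne0$. As $\fg_1$ is symplectic, $w$ is proportional to the vector $\xi^\sharp$ dual to $\xi$.

Suppose that $\omega(\xi^\sharp,\zeta^\sharp)\ne0$ for some $\xi,\zeta\in\Xi_j$. Then $\xi\otimes\xi^\sharp$ and $\zeta\otimes\zeta^\sharp$ generate a copy of $\mathfrak{sl}_2$ in $\fg_1\otimes\C$ whose standard representation occurs exactly once in $V_\C$. But, by Lemma \ref{pure}, the semisimplification of $V$ is $V^+\oplus V^-$, with $H$ positive on $V^+$ and negative on $V^-$. Since $V$ is self-dual, $V^-\simeq(V^+)^*$. So the standard representation occurs an even number of times, a contradiction.

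Therefore $\CC_j$ is a proper coisotropic integrable distribution. Its symplectic orthogonal is spanned by the Hamiltonian fields of the local first integrals of $\CC_j$. These fields commute, and their span is isotropic. Declaring them parallel defines a canonical flat torsion-free connection along the leaves they span. This contradicts Proposition \ref{flat}.
\end{proof}

\subsection{A homogeneous structure}

By (a) and (c), the projections $\RR_{j+2}\to\RR_{j+1}\to\RR_j$ are isomorphisms. So $\RR_{j+1}$ defines a flat connection on $\RR_j$, and each element of $\RR_j$ is the jet of a unique local vector field preserving $P_j$. These fields form a canonical local system of finite-dimensional Lie algebras $\fl$. They are regular, symplectic and transitive, and their linear isotropy is $\fg_1$.

\begin{lemma}\label{reductive}
The algebra $\fl$ is semisimple, and its isotropy subalgebra is the centraliser of a semisimple element.
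\end{lemma}

\begin{proof}
If the radical is nonzero, let $\mathfrak a$ be the last nonzero term of its derived series. It is a canonical abelian ideal. Its orbits have constant dimension because $\fl$ is transitive. They carry the flat torsion-free connection for which $\mathfrak a$ is parallel. The symplectic product of two commuting symplectic fields is constant, so Proposition \ref{flat} excludes this case.

Thus $\fl$ is semisimple. Let $\mathrm B$ be its Killing form, and let $p\in O$ be periodic. By Whitehead's lemmas, there is a unique $\mu\in\fl$ such that $\omega_p(Z,Z')=\mathrm B(\mu,[Z,Z'])$ for all $Z,Z'\in\fl$. The isotropy subalgebra $\fl_0$ is the centraliser of $\mu$.

The return map is an automorphism of $\fl$ which fixes $\mu$, and hence fixes the nilpotent part $\mu_n$ of $\mu$. The Jacobson--Morozov theorem, applied in the centraliser of the semisimple part, gives $\mu_n\in[\fl,\mu]$. This space is equivariantly isomorphic to $\fl/\fl_0=T_pN$, on which the return map is hyperbolic. So $\mu_n=0$.
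\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{reductive}, $\fg_1$ acts semisimply on $V$, so $G$ is reductive. By Lemmas \ref{pure} and \ref{split}, the bundles $E^u$ and $E^s$ are regular and $\fl$-invariant on $O$. The decomposition $\fl=\fl_0\oplus\fl_0^\perp$ defines a $\G$-invariant regular connection $\nabla$ on $O$, the canonical connection of a reductive homogeneous space. Its torsion and curvature are parallel, and so are $\omega$ and the projection onto $E^u$ along $E^s$ \cite[Chap.\,X]{KN}.

Pull $\nabla$ back to the bundle $\TT$, and subtract a regular connection defined on all of $SM$. Proposition \ref{extend} applies to this difference and to the projection onto $E^u$. So both extend regularly, and the parallelism identities hold on all of $N$.

A connection with parallel torsion and curvature is analytic in its normal coordinates \cite[Thm\,VI.7.7]{KN}. Finite smoothness suffices here, since in these coordinates the structure equations become ordinary differential equations with constant coefficients. Hence $N$ has a $\G$-invariant analytic structure for which $\omega$, $E^u$ and $E^s$ are analytic. Choose local trivialisations of $S\widetilde M\to N$ in which $\lambda$ is $dt$ plus an analytic primitive of $\omega$. They give $SM$ an analytic structure, $C^1$-compatible with the original one, for which the flow is contact Anosov with analytic splitting.

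By the theorem of \cite{BFL}, such a flow has the following form. On a finite cover, there is a closed $1$-form $\alpha$ with $1+\alpha(X)>0$ such that the flow of $X/(1+\alpha(X))$ is smoothly conjugate to the geodesic flow of a closed negatively curved locally symmetric space $M_0$. As $d\ge3$, the cover is $SM'$ for a finite cover $M'$ of $M$, and $\pi_1(M')\simeq\pi_1(M_0)$.

The lengths of the closed geodesics satisfy $\ell_0(\gamma)=\ell(\gamma)+\int_\gamma\alpha$. Comparing $\gamma$ with $\gamma^{-1}$ shows that $\alpha$ is exact. So the two geodesic flows are $C^1$-conjugate. The conjugacy preserves the topological entropy. It also preserves the contact form, which is determined by $X$ and $E^u\oplus E^s$. Thus $M'$ and $M_0$ have the same entropy and the same volume.

Finally, the natural map of \cite{BCG} is a $C^1$ homotopy equivalence $M'\to M_0$. When the entropies agree, its Jacobian is at most $1$ in absolute value, with equality only where its differential is an isometry. On the source, its construction uses only the Patterson--Sullivan measures and the first derivatives of the Busemann functions, so it applies to a $C^r$ metric. Equality of the volumes forces equality everywhere, and $M'$ is isometric to $M_0$.
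\end{proof}

\begin{proof}[Proof of Corollaries \ref{katok} and \ref{gap}]
Conditions (i) and (ii) both say that the Liouville and Bowen--Margulis measures coincide \cite{Le}. They imply (iii) by Theorem \ref{main}. Conversely, (iii) implies that the unstable Jacobian is constant, which gives (i).

The topological entropy is the volume growth rate of $\widetilde M$. The Liouville entropy is the average of the trace of the positive solution of the Riccati equation. Both depend continuously on the metric in the $C^2$ topology. Corollary \ref{gap} follows by compactness.
\end{proof}

\appendix

\section{Separately regular line fields}

The following statement resembles Journ\'e's lemma \cite{Jo}, but it assumes no uniform bound along the leaves. It holds for every transitive Anosov flow satisfying \eqref{rates}.

\begin{proposition}\label{journe}
Let $\Delta^u$ and $\Delta^s$ be open discs in an unstable and a stable leaf, carrying regular line fields in a flow bundle. Assume that the flow maps one field to the other along every orbit which meets both discs. After shrinking the discs, there is a regular invariant line field on a large set which agrees with both fields along these orbits.
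\end{proposition}

On each disc, choose a section $Z$ spanning the line and a dual section $Z^*$ with $Z^*\cdot Z=1$. Shrinking the discs, we assume that their derivatives are bounded. Fix a small transverse disc $\Sigma$ on which the bundle is trivial, and call its stable and unstable leaves \emph{plaques}.

A plaque has \emph{height at most} $h$ if it comes from a part of $\Delta^u$ or $\Delta^s$ by following the flow, and if the transported sections $Z$ and $Z^*$ have $C^k$ norms at most $h$ on it. Here $k$ is fixed and large. We write $\ell$ for the transported line. By assumption, the two definitions of $\ell$ agree where plaques cross.

\begin{lemma}
There is $Q$, depending only on the data, such that the plaques of each kind with height at most $\rho^{-Q}$ are $\rho^2$-dense for all small $\rho$.
\end{lemma}

\begin{proof}
Flow a stable disc of radius $\rho^2$ backwards for a time $t=2\log(1/\rho)+O(1)$. By minimality of the weak stable foliation, its image meets the middle of $\Delta^u$, up to a bounded shift of time. The unstable plaque through the corresponding point is contracted into $\Delta^u$. The transport is a product of $O(t)$ factors with bounded derivatives along this plaque. Leibniz's rule bounds its $C^k$ norm by $O(t^ke^{Ct})$, where $C$ is the growth rate of the bundle. The stable case is symmetric.
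\end{proof}

Put $\alpha=\theta/10$ and $\sigma=\rho^\alpha$. A \emph{$\rho$-cube} is a cube of size $\rho$ in affine coordinates $(x,y)$ whose axes are tangent to the two plaques through its centre. We always dilate these coordinates by $1/\rho$. Each plaque meeting the cube is then a graph whose derivatives of order $j\ge1$ are $O(\sigma^j)$.

On each axis, fix a finite set which is unisolvent for polynomials of degree at most $m$. A \emph{grid} of order $m$ consists of one plaque crossing the axis at distance $o(1)$ from each point of these sets. We write $\ell$ in an affine chart of projective space. A grid is \emph{flat} if, on its plaques and inside the doubled cube,
$$|\ell|\le1\qquad\hbox{and}\qquad|D^j\ell|\le\sigma^j\quad(1\le j\le m+1).$$

\begin{lemma}\label{grid}
Assume that $L=\alpha(m+1)-4Q>0$, that $\rho$ is small, and that a $\rho$-cube has a flat grid of order $m$. Then there is a polynomial $\Pi$, of bounded degree and oscillation $O(\sigma)$, such that $\ell-\Pi$ and its derivatives up to order $k$ are $O(\rho^L)$ along every plaque of height at most $\rho^{-2Q}$ in the cube.
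\end{lemma}

\begin{proof}
The crossings of the grid are a small perturbation of a product of unisolvent sets. So we can interpolate $\ell$ at these crossings by $\Pi=\sum_\beta x^\beta\Pi_\beta(y)$, of degree at most $m$ in $x$ and at most $m$ in $y$. Let $K=\max_\beta\sigma^{-\deg\beta}\|\Pi_\beta\|$. Along any unstable plaque, the derivatives of $\Pi$ of order $j$ are $O(K\sigma^j)$.

On an unstable plaque of the grid, $\ell-\Pi$ vanishes on a unisolvent set, and its derivatives of order $m+1$ are $O((K+1)\sigma^{m+1})$. The same bound therefore holds at all lower orders. If this plaque passes through $(0,y_0)$, comparing derivatives at $x=0$ gives
$$|\Pi_\beta(y_0)|\le C\Big(\sigma^{\deg\beta}+(K+1)\sigma^{m+1}+\sum_{\deg\gamma<\deg\beta}\sigma^{\deg\beta-\deg\gamma}\|\Pi_\gamma\|\Big).$$
The points $y_0$ form a unisolvent set. Induction on $\deg\beta$ yields $K\le C+C(K+1)\sigma$, so $K$ is bounded. The same argument applies to stable plaques. Thus $\ell-\Pi=O(\sigma^{m+1})$ on the whole grid, and the derivatives of $\Pi$ of order $j$ are $O(\sigma^j)$ along every plaque.

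Now take a plaque of height at most $h=\rho^{-2Q}$. Write $Z=(Z_0,Z_1)$, so that $\ell=Z_1/Z_0$, and let $W=Z_1-Z_0\Pi$. The derivatives of $W$ of order $j$ are $O(h\sigma^j)$, and $W=O(h\sigma^{m+1})$ at the crossings with the grid. Hence $W$ and all its derivatives are $O(h\sigma^{m+1})$. From $1=Z_0\,Z^*\cdot(1,\Pi)+Z^*\cdot(0,W)$, we see that $Z_0\ne0$ and that
$$\ell-\Pi=\frac W{Z_0}=\frac{Z^*\cdot(1,\Pi)}{1-Z^*\cdot(0,W)}\,W.$$
The right-hand side and its derivatives are $O(h^2\sigma^{m+1})=O(\rho^L)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{journe}]
Fix $m_0$ with $\alpha(m_0+1)>4Q$. We first find one flat grid of order $m_0$ at an arbitrarily small scale $\rho$.

Consider a cube of size $\rho'=\rho^{1-2\alpha}$. Before dilation, its plaques are parallel to the axes up to $O(\rho'^{1+\theta})=o(\rho)$. On a plaque of height at most $\rho^{-Q}$, we have $|Z|\ge\rho^Q$. In the coordinates of the $\rho'$-cube, $Z$ is within $o(\rho^Q)$ in $C^{m_0+1}$ of a polynomial whose degree depends only on the data. By the Remez inequality \cite{BG}, outside an arbitrarily small proportion of the plaque, $|Z|$ is at least a constant times the $C^{m_0+1}$ norm of $Z$. Around any point where this holds, the derivatives of $\ell$ of order $1\le j\le m_0+1$ are $O(\sigma^{2j})$ at scale $\rho$.

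Choose a centre $(x,y)$ at random in the middle of the $\rho'$-cube. Build a grid around it from such plaques, the unstable ones depending only on $y$ and the stable ones only on $x$. By Fubini's theorem, for some centre the preceding estimate holds on all of them. Centre the affine chart at one value of $\ell$ on this grid. The grid is then flat, and $\ell=O(\sigma)$ on it.

Now set $\rho_0=\rho$ and $\rho_{i+1}=\rho_i^2$. In a $\rho_i$-cube with a flat grid, Lemma \ref{grid} bounds the derivatives of $\ell$ on all plaques of height at most $\rho_{i+1}^{-Q}$. At scale $\rho_{i+1}$, their derivatives of order $j$ are therefore $O(\rho_{i+1}^{j/2})$. Since $\alpha<1/2$, every $\rho_{i+1}$-cube well inside the previous cube has a flat grid. The increases of $|\ell|$ and the losses at the boundary are summable. So the induction continues on a fixed open set $\Sigma'$. For any fixed $m$ and all large $i$, it also provides flat grids of order $m$.

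Given $k'$, choose $m$ such that $L>4k'$. Consider the polynomials of two overlapping cubes, at scales $\rho_i$ or $\rho_{i+1}$. Both are $O(\rho_i^L)$-close to $\ell$ on a $\rho_{i+1}^2$-dense family of plaques, hence to each other. Glue the polynomials of scale $\rho_i$ by a partition of unity, and call the result $\ell_i$. In the undilated coordinates,
$$\|\ell_{i+1}-\ell_i\|_{C^{k'}}=O(\rho_i^{L-4k'}).$$
So $\ell_i$ converges in $C^{k'}(\Sigma')$. The estimate of Lemma \ref{grid} is local, and applies to any given transported piece of $\Delta^u$ or $\Delta^s$ once $i$ is large. The limit therefore agrees with all the transported fields. These fields are invariant and are defined on a dense set, so the limit extends to an invariant field on the saturation of $\Sigma'$.
\end{proof}

\section{Extension from a large set}

Here $Y=SM$. Related results on the propagation of regularity are due to T.\,Lefeuvre and R.\,Potrie \cite{LP}.

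\begin{proposition}\label{extend}
Let $v$ be a regular section of a flow bundle over a large set $O$. If $(\vp_1)_*v-v$ extends to a regular section over $SM$, then so does $v$.
\end{proposition}

\begin{proof}
We first prove that $v$ is bounded. Let $B(z)$ be the closed unstable ball of a fixed small radius around $z$. Choose $k$ larger than the growth rate of the bundle, and put $S(z)=\|v\|_{C^k(B(z))}$ when $B(z)\subset O$. For a large integer $T$, we have $\vp_{-T}B(\vp_Tz)\subset B(z)$, and the chain rule gives
$$S(\vp_Tz)\le\tfrac14S(z)+C\|v\|_{C^{k-1}(B(z))}+C.$$

The set $O$ contains a dense weak stable leaf, so it is dense in every unstable leaf. By compactness, for each $\de>0$, some compact subset of $O$ meets every unstable ball of radius $\de$. Hence $\|v\|_{C^0(B(z))}\le C\de\,S(z)+C_\de$. Interpolating between $C^0$ and $C^k$, and taking $\de$ small, we get
$$S(\vp_Tz)\le\tfrac12S(z)+C'.$$
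For almost every $z$, the points $\vp_{-jT}z$ return infinitely often to a fixed open set on which $S$ is bounded, because the flow is mixing. So $S(z)\le2C'$ almost everywhere, and $v$ is bounded on $O$.

The jets of $v$ satisfy the same hypothesis, so they are bounded too. Two nearby points of $O$ can be joined inside $O$ by a path whose length is comparable to their distance. To see this, move them slightly onto a weak unstable leaf and a weak stable leaf contained in $O$, and pass through the local intersection of these leaves. Thus $v$ and its derivatives are Lipschitz on $O$ and extend to $SM$. Since $O$ has full measure by ergodicity, the extensions of the derivatives are the derivatives of the extension.
\end{proof}

\end{document}
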